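\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\Cox{\hfill \Box}
\newcommand{\Z}{{\bf Z}}
\newcommand{\R}{{\bf R}}
\renewcommand{\P}{{\bf P}}
\newcommand{\E}{{\bf E}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cP}{{\cal P}}

\begin{document}

\title{On near-critical and dynamical percolation in the non-planar case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider critical dynamical bond percolation, and let $\theta(p)$ be the static
percolation probability. For spherically symmetric trees, H\"aggstr\"om and
Pemantle showed that the root percolates at some times exactly when
$\int_{p_c}^1\theta(p)^{-1}dp<\infty$. Among lattices, such times have been
found only in the plane. We prove that they exist on every slab
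$\Z^2\times\{0,\ldots,k\}$, that they form a set of positive Hausdorff dimension,
and that $\theta(p)\geq c(p-p_c)^{1-\gamma}$ for some $\gamma>0$. The proof uses
no duality. It gives the same conclusions on $\Z^d$, for any $d\geq2$, under two
static hypotheses on critical crossing probabilities. These are expected to hold
for $d\leq 5$, but we do not verify them for $d=3,4,5$.
\end{abstract}

\section{Introduction}

Let $G$ be an infinite, connected, locally finite graph with a root $o$. In bond
percolation with parameter $p$, the edges are open independently with probability
$p$. We say that $o$ percolates if its open cluster is infinite. The probability
of this is denoted $\theta(p)$, and $p_c$ is the infimum of the $p$ with
$\theta(p)>0$. Grimmett \cite{G} is the standard reference.

In dynamical percolation, introduced by H\"aggstr\"om, Peres and Steif \cite{HPS},
each edge is resampled at the times of its own Poisson process of rate $1$. We
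always run this process in stationarity at $p=p_c$. Its law is denoted $\Psi$,
and its state at time $t$ is $\omega_t$. If $\theta(p_c)=0$, then the times at
which $o$ percolates have Lebesgue measure zero and are called exceptional. The
basic problem is to decide for which graphs they exist.

H\"aggstr\"om and Pemantle \cite{HP} related this problem to the shape of $\theta$
near $p_c$. They proved that a spherically symmetric tree with $\theta(p_c)=0$ has
exceptional times if and only if
\begin{equation} \label{integral}
\int_{p_c}^1\frac{dp}{\theta(p)}<\infty ,
\end{equation}
and they were interested in this as a guide to lattices. Two lattice regimes are
now understood. On $\Z^d$ with $d\geq 11$, the function $\theta$ grows linearly
from $p_c$ \cite{FH}, so (\ref{integral}) fails, and there are no exceptional
times \cite{HPS}. In the plane, (\ref{integral}) holds by a theorem of Kesten and
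Zhang \cite{KZ}. Exceptional times were found on the triangular lattice by Schramm
and Steif \cite{SS}, and on $\Z^2$ by Garban, Pete and Schramm \cite{GPS}; see
also Tassion and Vanneuville \cite{TV}. For $\Z^3$, a recent preprint \cite{O}
proves that $\theta(p_c)=0$, but both (\ref{integral}) and the existence of
exceptional times are open.

Two difficulties have to be overcome in order to find exceptional times.
\begin{enumerate}
\item
The mean-field bound $\theta(p)\geq c(p-p_c)$ just fails to give (\ref{integral}).
One has to show that there are more pivotal edges than this bound provides.
\item
One has to show that large-scale connections are forgotten about as soon as the
pivotal edges begin to be resampled.
\end{enumerate}
The known lattice solutions of both problems rely on planar duality. We give
solutions that do not. They apply first of all to slabs, where $\theta(p_c)=0$ is
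due to Duminil-Copin, Sidoravicius and Tassion \cite{DST}.

\medskip\noindent
{\bf Theorem 1.1:}
{\sl Let $G=\Z^2\times\{0,\ldots,k\}$, where $k\geq 0$. There are $\gamma,c>0$
such that the following hold.
\begin{description}
\item{(i)} With $\Psi$-probability $1$, the set of times at which $o$ percolates
has Hausdorff dimension at least $\gamma$.
\item{(ii)} $\theta(p)\geq c(p-p_c)^{1-\gamma}$ for all $p>p_c$. In particular,
{\rm (\ref{integral})} holds.
\end{description}
}

\medskip\noindent
As far as we know, no non-planar lattice was previously known to have exceptional
times.

Only two static properties of the slab enter the proof, and both make sense in
every dimension. Let $G=\Z^d\times\{0,\ldots,k\}$ with $d\geq2$ and $k\geq0$, so
that $k=0$ gives $\Z^d$. We identify a subset of $\R^d$ with the set of vertices
that project into it. Put $\Lambda_r(z)=z+[-r,r]^d$ and $\Lambda_r=\Lambda_r(0)$,
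and let $\partial\Lambda_r$ be the boundary of this cube. Write $\P$ for critical
percolation and $\lra$ for connection by an open path. The two properties are that,
for some $c>0$ and all integers $r\geq1$:
\begin{description}
\item{(H1)} $\P(\Lambda_r\lra\partial\Lambda_{2r})\leq 1-c$.
\item{(H2)} Partition $\partial\Lambda_{3r}$ into classes in any way, and identify
each class to a single vertex. Then any two classes $X$ and $Y$ satisfy, for
percolation at $p_c$ on the resulting graph $\Lambda_{3r}$,
\[
\P(X\lra Y)\geq c\,\P(X\lra\Lambda_r)\,\P(Y\lra\Lambda_r).
\]
\end{description}

\medskip\noindent
{\bf Theorem 1.2:}
{\sl If $G=\Z^d\times\{0,\ldots,k\}$ satisfies {\rm (H1)} and {\rm (H2)}, then
$\theta(p_c)=0$, and conclusions (i) and (ii) of Theorem 1.1 hold for $G$.}

\medskip\noindent
Property (H1) is the boundedness of crossing probabilities that underlies
hyperscaling; see Borgs, Chayes, Kesten and Spencer \cite{BCKS}. Property (H2) is
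a variant of the quasi-multiplicativity that Basu and Sapozhnikov \cite{BS}
conjecture for $d<6$. It differs from theirs in allowing boundary conditions and in
placing both sets on the outer boundary. We expect both properties to hold for
$d\leq5$. Theorem 1.2 does not settle the case of $\Z^3$, since we have not proved
either of them there. It reduces both the dynamical question and the strict
inequality $\beta<1$, for the exponent in $\theta(p)\approx(p-p_c)^\beta$, to
these two static estimates.

The closest earlier work is \cite{GPS}. From there we take the idea of comparing
two moments of the Fourier spectrum in a single box while an arbitrary set of other
edges is resampled, and the need for quasi-multiplicativity for pairs of
configurations. The iteration used to prove the latter goes back to Kesten
\cite{K}. Counting last pivotal edges is an idea of Aizenman and Barsky \cite{AB},
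and the planar form of Lemma 2.7 is due to Beffara (see the appendix of
\cite{GPS}). Exploring clusters from randomly marked vertices is as in Hutchcroft
\cite{H}. The new ingredients are a separation lemma that needs no dual paths
(Lemma 2.5), a way of gaining a constant factor over the mean-field bound at each
scale (Lemma 2.7), and a replacement of edge noise by block noise (Lemma 2.8).

\section{Proofs}

We begin with some notation. The supremum norm on $\R^d$ is denoted $|\cdot|$. A
path is {\em in} $Z$ if all its vertices are in $Z$, and {\em off} $K$ if none of
its vertices are in $K$. Put
\[
\alpha(r,R)=\P(\Lambda_r\lra\partial\Lambda_R),\qquad
\alpha(R)=\P(o\lra\partial\Lambda_R),
\]
where $o$ lies above the origin. The positive constants $c$ and $C$ may change from
line to line, and $\asymp$ means equality up to such constants. We ignore the
rounding of lengths to integers.

We use the Harris and BK inequalities, and two standard properties of the critical
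point: the cluster of $o$ has infinite expected size, and $\alpha(r,5r)\geq c$. (If
the latter probability were very small, a block argument would exclude percolation
slightly above $p_c$.) By Harris's inequality, moving $o$ within its column changes
its connection probabilities by bounded factors.

We also need two results from the literature. The first is classical for $k=0$.

\medskip\noindent
{\bf Lemma 2.1 (Newman, Tassion and Wu \cite[Corollary 3.2]{NTW}):}
{\sl Every slab satisfies {\rm (H1)}. Moreover, with probability at least $c$,
uniformly in $r$, there is an open circuit in $\Lambda_{2r}\setminus\Lambda_r$
whose projection surrounds $\Lambda_r$.}

\medskip\noindent
{\bf Lemma 2.2 (Schramm and Steif \cite{SS}):}
{\sl Let $\omega$ consist of finitely many independent coordinates, and let $V$ be
independent of $\omega$. Suppose that $\chi(\omega,V)\in\{0,1\}$ is computed by an
algorithm that knows $V$ and queries each coordinate with probability at most
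$\delta$. Let $f=\E[\chi\,|\,\omega]$, and obtain $\omega^v$ by resampling each
coordinate independently with probability $v$. Then
\[
\E[f(\omega)f(\omega^v)]\leq(\E f)^2+\delta v^{-2}\,\E f .
\]}

\noindent
This is slightly more general than the statement in \cite{SS}, so we recall the
argument. Let $f=\sum_Sf_S$ be the Efron--Stein decomposition, and let
$g=\sum_{|S|=j}f_S$ with $j\geq1$. Let $J$ be the set of queried coordinates and
$\cG$ the information gathered, including $V$. Given $\cG$, the level $j$ part of
$g$ consists of the terms with $S\cap J=\emptyset$. Hence
\[
\E[g^2|\cG]\geq\E[g|\cG]^2+\sum_{|S|=j,\ S\cap J=\emptyset}\E f_S^2 ,
\]
so that $\E\big[\E[g|\cG]^2\big]\leq j\delta\,\E g^2$. Since
$\E g^2=\E\big[\chi\,\E[g|\cG]\big]$, Cauchy--Schwarz gives
$\E g^2\leq j\delta\,\E f$. Now multiply by $(1-v)^j$ and sum over $j$.

\medskip\noindent
{\bf Proof of Theorem 1.1, given Theorem 1.2:}
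We have to check (H2), and we use local modifications of the kind found in
\cite{DST,NTW,BS}. We may assume that $r>k$. By Lemma 2.1 and Harris's inequality,
with probability at least $c\,\P(X\lra\Lambda_r)\P(Y\lra\Lambda_r)$ both classes
are connected to $\Lambda_r$ and a circuit as in Lemma 2.1 exists. Let $\Gamma$ be
the first such circuit in some fixed order. The clusters of $X$ and $Y$ both come
within graph distance $k$ of $\Gamma$.

Let $L\supset\Gamma$ be a connected open subgraph, and let $K$ be a cluster that is
disjoint from $L$ and comes within distance $k$ of $\Gamma$. To {\em attach} $K$ to
$L$, take a shortest path from $K$ to $\Gamma$ and stop it at its first visit to
$L$. Open its edges, and close all other edges at its interior vertices.

First attach the cluster of $X$ to $L=\Gamma$, unless it already contains $\Gamma$.
Only edges with both endpoints within distance $k$ of $\Gamma$ are changed, so the
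cluster of $Y$ still comes within that distance. Next let $L$ be the union of
$\Gamma$ and the first open self-avoiding path from $X$ to $\Gamma$. Attach the
cluster of $Y$ to $L$, unless it already contains $L$. Now $X\lra Y$.

In each step the new path is the only link between $K$ and $L$, and it lies on no
open cycle. Thus $L$ is unchanged by the step. The place of the modification can be
recovered as the only vertex at which an open path from $X$, respectively $Y$, can
first meet $L$. So each step changes boundedly many edges and is boundedly many to
one, and (H2) follows. $\Cox$

\medskip\noindent
From now on we assume (H1) and (H2). Lemmas 2.3--2.6 show how to glue two clusters
while keeping them distinct. Lemmas 2.7 and 2.8 then deal with the two difficulties
listed in the introduction.

Conditioning on some edges amounts to deleting the closed ones and contracting the
open ones. Call a graph {\em intact on} $U$ if it arises from $G$ by deleting edges
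and identifying vertices, with no edge in $U$ deleted and no vertex of $U$
identified with another. A {\em source} is a set of vertices outside $U$, treated
as a single vertex. Suppose that the graph is intact on $\Lambda_{3r}(z)$.
Conditioning on the edges outside this cube, and applying (H2) and then Harris's
inequality, we get for any two sources
\begin{equation} \label{glue}
\P(X\lra Y)\geq c\,\P(X\lra\Lambda_r(z))\,\P(Y\lra\Lambda_r(z)).
\end{equation}

\medskip\noindent
{\bf Lemma 2.3:}
{\sl Let $U\subset\R^d$ be bounded, open and connected, let $F\subset U$ be
compact, let $D\subset U$ be a cube, and let $\delta>0$. There is $c>0$ such that
the following hold for large $r$, with (a) and (b) valid for any sources in any
graph that is intact on $rU$.
\begin{description}
\item{(a)} $\P(X\lra rD)\geq c\,\P(X\lra rF)$.
\item{(b)} $\P(X\lra Y)\geq c\,\P(X\lra rF)\,\P(Y\lra rF)$.
\item{(c)} With probability at least $c$, no open path of $G$ starting in $rF$
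reaches distance $\delta r$ from its starting point.
\end{description}}

\medskip\noindent
{\bf Proof:}
Since $\alpha(\rho,5\rho)\geq c$, there is $z\in\partial\Lambda_{5\rho}$ such that
$\Lambda_\rho\lra\Lambda_\rho(z)$ in $\Lambda_{5\rho}$ with probability at least
$c$. Reflect in the face containing $z$ and apply (\ref{glue}) at $z$. By symmetry,
two cubes of radius $\rho$ whose centres differ by $10\rho$ along a coordinate axis
are connected, within distance $20\rho$ of either centre, with probability at least
$c$.

Take $\rho$ to be a small multiple of $r$, and cover $rF$ by boundedly many cubes
of radius $\rho$. One of them is reached from $X$ with probability at least
$c\,\P(X\lra rF)$. By (\ref{glue}), with $Y$ the next cube, such an estimate
survives a step of length $10\rho$ at the cost of a constant. Boundedly many steps
within $rU$ lead into $rD$, which proves (a). For (b), use (a) to bring both sources
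to one small cube, and apply (\ref{glue}). For (c), cover $rF$ by small cubes and use
(H1) and Harris's inequality. $\Cox$

\medskip\noindent
Applying (b) in an annulus, and (H1) in disjoint annuli, we obtain
\begin{equation} \label{onearm}
\alpha(r,R)\asymp\frac{\alpha(R)}{\alpha(r)},\qquad
c\Big(\frac rR\Big)^C\leq\alpha(r,R)\leq C\Big(\frac rR\Big)^c
\qquad(1\leq r\leq R).
\end{equation}
In particular $\theta(p_c)=0$.

We shall mostly use Lemma 2.3 in the following way, which we call {\em routing}.
Suppose that we have conditioned on a cluster $K$, possibly a cluster within some
region, so that the edges with no endpoint in $K$ are still independent. Let $U$ be
disjoint from $K$. Let $Z$ be a closed set with bounded boundary that contains the
sources and all identified vertices. (Here $U$, $F$, $D$ and $Z$ are fixed shapes
dilated by a large factor.) Apply (a) or (b) in the graph $(Z\cup U)\setminus K$.
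Apply (c) to the points at a small distance from $Z\cup U$; this involves different
edges. Thus, at the cost of a constant factor in conditional probability, a
connection from $X$ to $F$ in $Z\setminus K$ can be prolonged to $D$, or two such
connections can be joined. At the same time the cluster of $X$ off $K$ is
{\em confined} to a prescribed small neighbourhood of $Z\cup U$.

We now define the two-cluster events. A {\em scale} is a power of $8$. Let $e$ be
an edge with endpoints $x^+$ and $x^-$, centre all cubes at $x^+$, and work in
$G\setminus e$. Let $X^+$ and $X^-$ be two distant sources. Put
$D^\pm_\rho=\Lambda_{\rho/10}((\pm\rho,0,\ldots,0))$ and
\[
I^\pm_\rho=\Lambda_{\rho/2}\cup(\Lambda_{2\rho}\cap\{\pm x_1\geq0\}),\qquad
O^\pm_\rho=\{|x|\geq2\rho\}\cup\{\pm x_1\geq\rho/2\}.
\]
Consider the following events.
\begin{description}
\item{$\cA_\rho$:} both $x^+$ and $x^-$ are connected to $\partial\Lambda_\rho$,
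but they are not connected to each other in $\Lambda_\rho$.
\item{$\cB_\rho$:} both $X^+$ and $X^-$ are connected to $\Lambda_\rho$, but they
are not connected to each other without the edges of $\Lambda_\rho$.
\item{$\cA^*_\rho$:} the clusters of $x^\pm$ are distinct, meet $D^\pm_\rho$, and
lie in $I^\pm_\rho$, respectively.
\item{$\cB^*_\rho$:} the clusters of $X^\pm$ are distinct, meet $D^\pm_\rho$, and
lie in $O^\pm_\rho$, respectively.
\item{$\cP_e$:} $x^+\lra X^+$ and $x^-\lra X^-$, but $X^+\not\lra X^-$.
\end{description}
Let $\cF_\rho$ be generated by the edges not in $\Lambda_\rho$, and put
\[
\pi_e(\rho)=\P(\cA_\rho),\qquad N(\rho)=\rho^d\max_e\pi_e(\rho),\qquad
\bar N(r)=\sum_{\mbox{\scriptsize scales }\rho\leq r}N(\rho).
\]
One should think of $N(\rho)$ as the number of pivotal edges at scale $\rho$. In
the next two lemmas the sources $X^\pm$ are arbitrary sets outside
$\Lambda_{8\rho}$.

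\medskip\noindent
{\bf Lemma 2.4:}
{\sl For large scales $\rho$ we have
\begin{description}
\item{(i)} $\P(\cA^*_\rho)\geq c\,\P(\cA^*_{\rho/8})$,
\item{(ii)} $\P(\cB^*_{\rho/8}|\cF_{8\rho})\geq c\,\P(\cB^*_\rho|\cF_{8\rho})$,
\item{(iii)} $\P(\cP_e|\cF_{8\rho})\geq
c\,\P(\cA^*_{\rho/8})\,\P(\cB^*_\rho|\cF_{8\rho})$.
\end{description}}

\medskip\noindent
{\bf Proof:}
Let $U^\pm_\rho$ be the open $\rho/100$-neighbourhood of the union of
$D^\pm_{\rho/8}$, $D^\pm_\rho$ and the segment between their centres. Then
$U^+_\rho$ is at positive distance from $I^-_{\rho/8}\cup O^-_\rho\cup U^-_\rho$,
and likewise with the signs exchanged.

For (i), start from $\cA^*_{\rho/8}$. Condition on the cluster of $x^-$, and route
$x^+$ through $U^+_\rho$ to $D^+_\rho$, with $Z=I^+_{\rho/8}$. The new cluster of
$x^+$ is confined, so it misses $U^-_\rho$. Condition on it, and route $x^-$ in the
same way. Part (ii) is the same with $Z=O^\pm_\rho$.

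For (iii), start from $\cA^*_{\rho/8}\cap\cB^*_\rho$; these two events depend on
disjoint sets of edges. Condition on the clusters of $x^-$ and $X^-$. The
connections of $x^+$ to $D^+_{\rho/8}$ and of $X^+$ to $D^+_\rho$ lie in disjoint
regions and are therefore conditionally independent. Join them through $U^+_\rho$,
with $Z=I^+_{\rho/8}\cup O^+_\rho$. Then condition on the resulting confined
cluster, and join $x^-$ to $X^-$ through $U^-_\rho$. $\Cox$

\medskip\noindent
{\bf Lemma 2.5:}
{\sl For every $\varepsilon>0$ there is $C$ such that for all large scales $\rho$,
\[
\P(\cB_\rho|\cF_{8\rho})\leq
C\,\P(\cB^*_\rho|\cF_{8\rho})+\varepsilon1_{\cB_{8\rho}},\qquad
\P(\cA_\rho|\xi)\leq C\,\P(\cA^*_\rho|\xi)+\varepsilon1_{\cA_{\rho/8}},
\]
where $\xi$ is the configuration in $\Lambda_{\rho/8}$.}

\medskip\noindent
{\bf Proof:}
We prove the first inequality. Condition on $\cF_{8\rho}$; we may assume that
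$\cB_{8\rho}$ occurs. Let $b=\eta\rho$ with $\eta$ small, and divide
$\{4\rho\leq|x|\leq6\rho\}$ into concentric layers of thickness $20b$. For the
layer with middle radius $a$, put
\[
\Omega_i=\{|x|\geq a-(i-1)b\}\quad(i=1,2,3),\qquad\Omega=\{|x|\geq a-10b\},
\]
and let $K^\pm_i$ be the cluster of $X^\pm$ in $\Omega_i$. Let $z$ range over a
fixed finite $b$-net of $\partial\Lambda_a$. Call $z$ a {\em tip} if one of the
following holds.
\begin{description}
\item{(T1)} $K_1^+$ meets $\Lambda_b(z)$ and $K_2^-$ misses $\Lambda_{2b}(z)$.
\item{(T2)} $K_2^-$ meets $\Lambda_{2b}(z)$ and $K_3^+$ misses $\Lambda_{3b}(z)$.
\end{description}
Call the layer {\em bad} if $X^+$ reaches $\partial\Lambda_a$, the sources are not
connected in $\Omega$, and there is no tip.

We claim that, given all edges outside $\Lambda_{a+10b}$, the layer is bad with
probability at most $1-c$, where $c$ does not depend on $\eta$. Let $q^\pm(z)$ be
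the conditional probability that $X^\pm\lra\Lambda_{3b}(z)$ in $\Omega$. If
$q^+(z)$ and $q^-(z)$ are both at least $1/4$ for some $z$, then the claim follows
from (\ref{glue}). Suppose that there is no such $z$. In a bad layer, $K_1^+$ meets
$\Lambda_b(z)$ for some $z$, and then $K_2^-$ meets $\Lambda_{2b}(z)$. Hence one of
two cases occurs:
\begin{itemize}
\item $K_1^+$ meets $\Lambda_b(z)$ for some $z$ with $q^-(z)<1/4$;
\item $K_2^-$ meets $\Lambda_{2b}(z)$ for some $z$ with $q^+(z)<1/4$.
\end{itemize}
In the first case, condition on $K_1^+$ and pick such a $z$. The layer can be bad
only if $X^-$ reaches $\Lambda_{2b}(z)$ off $K_1^+$, which has probability less
than $1/4$. The second case is treated in the same way by conditioning on $K_2^-$.
So the layer is bad with probability at most $1/2$, and the claim follows.

Fix $\eta$ so small that all layers are bad with probability at most $\varepsilon$.
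On $\cB_\rho$, either all layers are bad or there is a tip. There are boundedly
many possible tips. It therefore suffices to bound by $C\,\P(\cB^*_\rho)$ the
probability that $\cB_\rho$ occurs and a given $z$ satisfies (T1). The case (T2) is
the same, with the signs exchanged and the indices increased by one.

Let $F$ be the closure of $\partial\Omega_2\setminus\Lambda_{2b}(z)$. On the event
in question, $K_2^-$ meets $F$ and does not contain $X^+$. Choose connected open
subsets $U^+\supset\Lambda_b(z)\cup D^+_\rho$ and $U^-\supset F\cup D^-_\rho$ of
$\Lambda_{7\rho}$, with closures in the interiors of $O^+_\rho$ and $O^-_\rho$, such
that $U^+\cap\Omega_2\subset\Lambda_{2b}(z)$ and $U^-$ is at positive distance from
$\Omega_1\cup U^+$. This is possible also for $d=2$, since an annulus slit along
one thin tube remains connected.

Condition on $K_2^-$, and route $X^+$ through $U^+$ to $D^+_\rho$, with
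$Z=\Omega_1$. The confined cluster stays away from $U^-$. The unexplored edges at
$K_2^-$ all start in $F$, so this cluster is the full cluster of $X^+$. Condition
on it, and route $X^-$ from $F$ through $U^-$ to $D^-_\rho$, with $Z=\Omega_2$. Now
$\cB^*_\rho$ occurs.

The second inequality is proved in the same way, going outwards. The layers are
taken in $\{\rho/6\leq|x|\leq\rho/3\}$, the sets $\Omega_i$ and $\Omega$ are cubes,
and $x^\pm$ and $I^\pm_\rho$ replace $X^\pm$ and $O^\pm_\rho$. $\Cox$

\medskip\noindent
For a set $W$ of edges, let $\omega^W$ be obtained from $\omega$ by resampling the
edges of $W$. For a function $h$ of the configuration, put
\[
\|h\|_W^2=\E[h(\omega)h(\omega^W)]=\sum_{S\cap W=\emptyset}\hat h(S)^2 ,
\]
where $\hat h(S)$ are the coefficients in the orthonormal Fourier--Walsh basis for
$\P$. This is a seminorm. Conditional expectation given a set of edges does not
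increase it, and $|h|\leq h'$ implies $\|h\|_W\leq\|h'\|_W$. Events are identified
with their indicators. Let $\nabla_eh$ be the value of $h$ with $e$ open minus its
value with $e$ closed.

\medskip\noindent
{\bf Lemma 2.6:}
{\sl Let $X^\pm$ lie outside $\Lambda_R$, let $f$ be the indicator of
$X^+\lra X^-$ in $G$, and let $\rho\leq R/8^3$ be a large scale. Then
\begin{equation} \label{outerqm}
\P(\cB_\rho)\leq C\,\P(\cB^*_\rho)+C(\rho/R)^{4d}.
\end{equation}
If $W$ contains no edge of $\Lambda_\rho$, then
\begin{equation} \label{qm}
\pi_e(\rho)\,\|\cB_{64\rho}\|_W^2\leq
C\,\|\nabla_ef\|_W^2+C\,\pi_e(\rho)(\rho/R)^{4d}.
\end{equation}}

\noindent
{\bf Proof:}
By Lemma 2.5,
$\pi_e(\rho)\leq C(\varepsilon)\P(\cA^*_\rho)+\varepsilon\pi_e(\rho/8)$. Take
$\varepsilon$ less than half the constant in Lemma 2.4(i), and iterate down to a
fixed scale, at which $\cA^*$ has positive probability. This gives
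\begin{equation} \label{innerqm}
\pi_e(\rho)\leq C\,\P(\cA^*_\rho).
\end{equation}

Next let $W$ be arbitrary, and put $\rho_j=8^j\rho$ and
\[
a_j=\|\cB_{\rho_j}\|_W,\qquad b_j=\|\P(\cB^*_{\rho_j}|\cF_{\rho_{j+1}})\|_W .
\]
By Lemma 2.4(ii), $b_{j+1}\leq C_0b_j$. The event $\cB_{\rho_{j+1}}$ contains
$\cB_{\rho_j}$ and belongs to $\cF_{\rho_{j+1}}$. So Lemma 2.5 and Cauchy--Schwarz
give
\[
a_j^2\leq\E\big[1_{\cB_{\rho_{j+1}}}(\omega^W)\,
\P(\cB_{\rho_j}|\cF_{\rho_{j+1}})(\omega)\big]
\leq C(\varepsilon)a_{j+1}b_j+\varepsilon a_{j+1}^2 .
\]
Hence $a_j\leq C(\varepsilon)b_j+\sqrt{2\varepsilon}\,a_{j+1}$. Choose
$\sqrt{2\varepsilon}\leq\min\{1/(2C_0),8^{-4d}\}$, and iterate until $\rho_j$ is
comparable with $R$, where we use $a_j\leq1$. We obtain
\begin{equation} \label{iterate}
a_0\leq a_2\leq Cb_0+C(\rho/R)^{4d}.
\end{equation}
When $W$ consists of all edges, this is (\ref{outerqm}).

Suppose now that $W$ has no edge in $\Lambda_\rho$. The conditional expectation of
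$\nabla_ef$ given the edges not in $W$ vanishes off $\cA_\rho$, an event that is
independent of $\cF_{8\rho}$. By Cauchy--Schwarz given $\cF_{8\rho}$, followed by
Lemma 2.4(iii) and (\ref{innerqm}),
\[
\pi_e(\rho)\,\|\nabla_ef\|_W^2\geq\big\|\E[\nabla_ef|\cF_{8\rho}]\big\|_W^2
\geq c\,\pi_e(\rho)^2b_0^2 .
\]
Together with (\ref{iterate}) this gives (\ref{qm}). $\Cox$

\medskip\noindent
The mean-field bound corresponds to $N(R)\alpha(R)\geq c$. The next lemma improves
it by a power.

\medskip\noindent
{\bf Lemma 2.7:}
{\sl There is $\sigma>0$ such that $N(R)\alpha(R)\geq cR^\sigma$ for all large
scales $R$.}

\medskip\noindent
{\bf Proof:}
{\em Step 1: a last pivotal edge.}
Let $\ell=\lambda R$ with $\lambda$ large, and put $z_i=(10i\ell,0,\ldots,0)$ and
$Q_i=\Lambda_R(z_i)$ for $i=0,1,2$. Let $a=\alpha(R,\ell)$. By (\ref{onearm}),
$\alpha(2R,\ell)\asymp\alpha(R,2\ell)\asymp a$, with constants independent of
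$\lambda$.

Condition on the edges of $\Lambda_\ell(z_0)$, and let $\phi$ be the conditional
probability that $Q_0\lra\partial\Lambda_{2\ell}(z_0)$. By Lemma 2.3(b) and Harris's
inequality, $Q_0$ is connected to both $Q_1$ and $Q_2$ with conditional probability
at least $c(\phi a)^2$. Since $\phi$ vanishes off an event of probability $a$, we
have $\E\phi^2\geq(\E\phi)^2/a\geq ca$. So both connections occur with probability
at least $ca^3$.

By the BK inequality, the probability that they occur and that one of the annuli
$\Lambda_\ell(z_i)\setminus\Lambda_{2R}(z_i)$ has two edge-disjoint crossings is at
most $Ca^4$. Fix $\lambda$ large, so that $a$ is small. Then, with probability at
least $c$, both connections occur, none of the three annuli has two edge-disjoint
crossings, and all open paths from $Q_0$ stay in $\Lambda_{CR}$.

Put $X^-=Q_0$ and $X^+=Q_1\cup Q_2$. On the above event, Menger's theorem shows
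that there are pivotal edges for $X^-\lra X^+$. Let $e$ be the last of them, with
$x^+$ on the side of $X^+$. By Menger's theorem again, there are two edge-disjoint
open paths from $x^+$ to $X^+$ that avoid $e$. Hence $x^+\notin\Lambda_{2R}(z_0)$.
Also $x^+\notin\Lambda_{2R}(z_1)$, since otherwise a path from $Q_0$ to $Q_2$, which
must use $e$, would cross the annulus around $Q_1$ twice. Similarly
$x^+\notin\Lambda_{2R}(z_2)$. So some fixed edge $e$, at distance more than $R$ from
the sources, is the last pivotal edge with probability at least $cR^{-d}$. From now
on cubes are centred at its endpoint $x^+$.

\smallskip\noindent
{\em Step 2: reduction to one scale.}
Let $K_\rho$ be the cluster of $x^-$ in $\Lambda_\rho\setminus e$, in the
configuration $\omega$. Let $\omega'$ be an independent copy of $\omega$. By an
{\em arm} we mean an $\omega'$-open path from $x^+$ to $\partial\Lambda_R$. Put
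\begin{align*}
w(\rho)&=\P(\omega\in\cP_e,\mbox{ and there is an arm off }K_\rho),\\
u(\rho)&=\P(\omega\in\cA_\rho,\mbox{ and }x^+\lra\partial\Lambda_\rho
\mbox{ in }\omega'\mbox{ off }K_\rho).
\end{align*}
Both functions are decreasing, and $u\geq w$. Conditioning on the cluster of $X^-$
in $G\setminus e$ and applying the BK inequality to the two paths of Step 1, we get
$w(R)\geq cR^{-d}$. On the other hand $w(1)\leq CR^{-d}N(R)\alpha(R)$. So it
suffices to prove that $w(R)\leq CR^{-\sigma}w(1)$.

Since $u\geq cR^{-d}$, there is $\delta>0$ such that at least half of the scales
$\rho\leq\sqrt R$ satisfy $u(8\rho)\geq\delta u(\rho)$. We shall prove that for
every large scale of this kind,
\begin{equation} \label{gain}
w(\rho)-w(512\rho)\geq c\,w(\rho),
\end{equation}
and this will finish the proof. Write $\alpha'=\alpha(32\rho,R)$. We have
$\P(\cB_{64\rho})\geq\P(\cP_e)\geq cR^{-d}$, so the error term in (\ref{outerqm})
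is negligible. By independence,
\begin{equation} \label{wupper}
w(\rho)\leq u(\rho)\,\P(\cB_{64\rho})\,\alpha'
\leq C\,u(\rho)\,\P(\cB^*_{64\rho})\,\alpha' .
\end{equation}

Let $\xi$ be the restriction of $\omega$ to $\Lambda_\rho$, which determines
$K_\rho$. Put
\[
q=1_{\cA_\rho}\,\P(x^+\lra\partial\Lambda_{2\rho}\mbox{ in }\omega'
\mbox{ off }K_\rho\,|\,\xi),\qquad n=\P(\cA^*_{8\rho}|\xi).
\]
Then $\E q\leq u(\rho)$. Lemma 2.5 with $\varepsilon=\delta/2$ gives
$\delta u(\rho)\leq u(8\rho)\leq C\,\E[qn]+\frac\delta2\E q$. By H\"older's
inequality, $\E[qn^3]\geq c\,u(\rho)$. In view of (\ref{wupper}), the inequality
(\ref{gain}) will follow from
\begin{equation} \label{cut}
\P(\cP_e,\mbox{ some arm off }K_\rho,\mbox{ no arm off }K_{512\rho}\,|\,\xi)
\geq c\,q\,n^3\,\P(\cB^*_{64\rho})\,\alpha' .
\end{equation}

\smallskip\noindent
{\em Step 3: cutting the arms.}
Condition on $\xi$, and also on the union $K^+$ of the clusters of $x^+$ and $X^+$
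in $\omega$. We keep only those values for which these two clusters are as required
in $\cA^*_{8\rho}\cap\cB^*_{64\rho}$. Let $s_1$ be the conditional probability that
$x^-\lra D^-_{8\rho}$ in $I^-_{8\rho}\setminus K^+$, and $s_2$ that
$X^-\lra D^-_{64\rho}$ in $O^-_{64\rho}\setminus K^+$. On the other values set
$s_1=s_2=0$. By independence of the inner and outer regions and Jensen's inequality,
\begin{equation} \label{jensen}
\E[s_1^3s_2\,|\,\xi]\geq n^3\,\P(\cB^*_{64\rho}).
\end{equation}

Let $H=(I^-_{8\rho}\cup U^-_{64\rho})\setminus K^+$, with $U^-_{64\rho}$ as in the
proof of Lemma 2.4. Let $K$ be the cluster of $x^-$ in $H$, so that
$K\subset K_{512\rho}$. Put $T=\{4\rho\leq|x|\leq8\rho\}$. Let $\cC$ be the event
that there are arms off $K_\rho$, but all of them meet $K\cap T$. We claim that
\begin{equation} \label{cutprob}
\P(\cC)\geq c\,s_1^2\,q\,\alpha' .
\end{equation}

The probability of $\cC$ does not change if we let $\omega'$ agree with $\omega$ on
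the edges of $H\cap T$, keeping everything else independent. Indeed, it is the
probability of an arm off $K_\rho$ minus the probability of an arm off
$K_\rho\cup(K\cap T)$. The first term depends only on the law of $\omega'$. For the
second, in both couplings the edges of $\omega'$ with no endpoint in $K\cap T$ have
their original law given $K$.

We work in the new coupling, and let $\zeta$ be the restriction of $\omega'$ to $T$.
Let $\cG$ be the event that $K$ reaches $\partial\Lambda_{32\rho}$ and no
$\zeta$-open path crosses $T$ off $K$. By Lemma 2.3(a), $K$ reaches
$\partial\Lambda_{32\rho}$ with probability at least $cs_1$. Given $K$, the second
requirement holds with probability at least $c$, by (H1). So $\P(\cG)\geq cs_1$.

On $\cG$, the configuration made of $\zeta$ in $T$ and of $\omega$ on $H$ outside
$T$ connects $\Lambda_{2\rho}$ to $\partial\Lambda_{32\rho}$. Hence
\[
\P(\cG|\zeta)\leq
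\P(\Lambda_{2\rho}\lra\partial\Lambda_{32\rho}\mbox{ in }\omega'\,|\,\zeta).
\]
Given $\zeta$, apply Lemma 2.3(b) to $\omega'$ twice, first in the annulus
$\{\rho<|x|<4\rho\}$ and then in $\{16\rho<|x|<64\rho\}$. This shows that an arm off
$K_\rho$ exists with conditional probability at least
$c\,q\,\alpha'\,\P(\cG|\zeta)$. Given $\zeta$, this event is independent of $\cG$,
and together they imply $\cC$. Therefore
$\P(\cC)\geq c\,q\,\alpha'\,\E[\P(\cG|\zeta)^2]$, which proves (\ref{cutprob}).

Now return to independent $\omega$ and $\omega'$. By Lemma 2.3(b), $x^-\lra X^-$ in
$H\cup(O^-_{64\rho}\setminus K^+)$ with probability at least $cs_1s_2$. The
conditional probability of $\cC$ given $\omega$ is increasing in $\omega$. So by
Harris's inequality both events occur with probability at least
$c\,s_1^3s_2\,q\,\alpha'$. Confine the cluster of $x^-$ as in routing, and average
over $K^+$ using (\ref{jensen}). Finally condition on $\omega'$ and on the cluster
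of $x^-$ with its edges, and join $x^+$ to $X^+$ through $U^+_{64\rho}$ as in Lemma
2.4(iii). This does not affect $K_{512\rho}$ or the arms, and it makes $\cP_e$
occur. We have proved (\ref{cut}). $\Cox$

\medskip\noindent
{\bf Lemma 2.8:}
{\sl Let $L\geq8$, let $r$ be a large scale, and let $R\geq8^4r$. Put
$v=N(r)/\bar N(r)$. For $t\geq1/\bar N(r)$,
\[
\Psi(\Lambda_R\lra\partial\Lambda_{LR}\mbox{ at times $0$ and $t$})
\leq C\alpha(R,LR)^2+C_Lv^{-2}(r/R)^c ,
\]
where only $C_L$ depends on $L$.}

\medskip\noindent
{\bf Proof:}
Let $f$ be the indicator of $\Lambda_R\lra\partial\Lambda_{LR}$, and let $f'\geq f$
be the indicator of $\Lambda_{2R}\lra\partial\Lambda_{LR/2}$. Partition $\Z^d$ into
cubes of side $4r$, and assign each edge to a cube containing one of its endpoints.
The resulting sets of edges are called blocks. We consider only the blocks that meet
the annulus $\{2R\leq|x|\leq LR/2\}$. They are at distance more than $R/2$ from the
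sources $\Lambda_R$ and $\partial\Lambda_{LR}$.

Fix such a block $B$ and a set $W$ of edges disjoint from $B$. Let $\mu$ be the
measure on sets of edges given by $\mu(S)=\hat f(S)^2$ for $S\cap W=\emptyset$, and
zero otherwise. Put $s=c_1/\bar N(r)$ with $c_1$ small. We claim that
\begin{equation} \label{local}
\sum_S\mu(S)\big(1-(1-s)^{|S\cap B|}\big)\geq
c_2v\,\mu(S\cap B\neq\emptyset)-C(r/R)^{4d}.
\end{equation}
Let $B^\circ$ be the set of edges within distance $r/2$ of the centre of $B$, and put
\[
m_1=\sum_{e\in B^\circ}\mu(S\ni e),\qquad
m_2=\sum_{e\neq e'\in B^\circ}\mu(S\ni e,e').
\]
The summands are constant multiples of $\|\nabla_ef\|_W^2$ and
$\|\nabla_e\nabla_{e'}f\|_W^2$.

Let $e\in B^\circ$, and centre the events $\cB$ at $e$. Let $\E_Bf$ be the average
of $f$ over the edges of $B$. Then $|f-\E_Bf|\leq1_{\cB_{64r}}$, so that
$\mu(S\cap B\neq\emptyset)\leq\|\cB_{64r}\|_W^2$. Summing (\ref{qm}) over $e$ gives
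\begin{equation} \label{first}
m_1\geq c\,N(r)\big(\mu(S\cap B\neq\emptyset)-C(r/R)^{4d}\big).
\end{equation}

For a pair $e,e'$, let $\rho$ be the largest scale such that $3\rho$ is at most
their distance. If $\nabla_e\nabla_{e'}f\neq0$, then $\cA_\rho$ occurs both at $e$
and at $e'$, and $\cB_{64\rho}$ occurs at $e$. These three events depend on disjoint
sets of edges. So for large $\rho$, by (\ref{qm}),
\[
\mu(S\ni e,e')\leq C\pi_e(\rho)\pi_{e'}(\rho)\|\cB_{64\rho}\|_W^2
\leq C\pi_{e'}(\rho)\big(\mu(S\ni e)+\pi_e(\rho)(\rho/R)^{4d}\big).
\]
For pairs at bounded distance we use $\mu(S\ni e,e')\leq\mu(S\ni e)$. There are at
most $C\rho^d$ edges $e'$ for each $e$ and $\rho$, and hence
\[
m_2\leq C\bar N(r)\,m_1+C\sum_{\rho\leq r}N(\rho)^2(r/\rho)^d(\rho/R)^{4d}
\leq C\bar N(r)\,m_1+C\bar N(r)^2(r/R)^{4d}.
\]
By Bonferroni's inequality, the left-hand side of (\ref{local}) is at least
$sm_1-s^2m_2$. For $c_1$ small this is at least $sm_1/2-C(r/R)^{4d}$. Now
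(\ref{first}) gives (\ref{local}).

If a random set $W$ of edges, independent of $\omega$, is resampled, then the
correlation $\E[f(\omega)f(\omega^W)]$ equals
$\sum_S\hat f(S)^2\P(S\cap W=\emptyset)$. This decreases as $W$ grows. Since
$1-e^{-t}\geq s$, the probability in the lemma is at most the correlation obtained
by resampling each edge of our blocks with probability $s$.

Go through the blocks one at a time. In each of them, replace this noise by the
noise that resamples the whole block with probability $c_2v$. Applying
(\ref{local}) conditionally on the resampled edges of the other blocks, we see that
each replacement lowers the correlation by at most $C(r/R)^{4d}$. There are at most
$C_L(R/r)^d$ blocks. So, up to an error $C_L(r/R)^{3d}$, it suffices to bound the
correlation of $f$ under block noise. This is at most the corresponding correlation
of $f'$, which depends only on our blocks.

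To compute $f'$, choose a radius uniformly between $2R$ and $3R$. Explore, block by
block, the open paths that start on the sphere of that radius and stay in the
annulus. A given block is within distance $\sqrt{rR}$ of the sphere with probability
at most $C\sqrt{r/R}$. Otherwise it is queried with probability at most
$C\alpha(8r,\sqrt{rR})$. So Lemma 2.2 applies with $\delta=C(r/R)^c$. Finally
$\E f'\leq C\alpha(R,LR)$, by (\ref{onearm}). $\Cox$

\medskip\noindent
{\bf Proof of Theorem 1.2:}
Mark each vertex independently with probability $1-e^{-h}$. Let $f_h(\omega)$ be the
conditional probability that $o$ is connected to a marked vertex, and put
$M=\E f_h$. Since the cluster of $o$ has infinite expected size, $h/M\to0$ as
$h\to0$. The main step is to show that for some $\gamma>0$ and all $t\in(0,1]$,
\begin{equation} \label{correlation}
\limsup_{h\to0}M^{-2}\,\E[f_h(\omega_0)f_h(\omega_t)]\leq Ct^{\gamma-1}.
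\end{equation}
The left-hand side is decreasing in $t$, so we may assume that $t$ is small.

Let $r$ be the smallest scale with $N(r)\geq1/t$. Then $N(r)\leq8^d/t$ and
$r\geq t^{-1/d}$. By Lemma 2.7 we also have $r\leq t^{-C}$, and therefore
$N(r)/\bar N(r)\geq c/\log(1/t)$. Fix a small $\eta>0$ and a large $L$, and put
$R_j=L^jrt^{-\eta}$. For small $t$, Lemma 2.8 and (\ref{onearm}) give
\begin{equation} \label{annuli}
\Psi(\Lambda_{R_j}\lra\partial\Lambda_{R_{j+1}}\mbox{ at times $0$ and $t$})
\leq C\,\frac{\alpha(R_{j+1})^2}{\alpha(R_j)^2}\qquad(j\geq0),
\end{equation}
with $C$ independent of $L$. Let $J$ be the least index with $\alpha(R_J)\leq t^2$.
Then $J\leq1+C\log(1/t)/\log L$.

Let $\tilde f$ be the conditional probability that $\Lambda_{R_J}$ is connected to a
marked vertex outside $\Lambda_{2R_J}$. Lemma 2.3(b), with these marked vertices as
one source and $o$ as the other, gives $\E\tilde f\leq CM/\alpha(R_J)$. The event in
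question is decided by exploring the clusters of the marked vertices. This queries
any given edge with probability at most $CM$. Applying Lemma 2.2 in a large finite
box and passing to the limit, we get
\begin{equation} \label{far}
\E[\tilde f(\omega_0)\tilde f(\omega_t)]\leq(\E\tilde f)^2+Ct^{-2}M\,\E\tilde f
\leq\frac{CM^2}{\alpha(R_J)^2}.
\end{equation}

Now $f_h\leq ChR_J^d+1_{\{o\lra\partial\Lambda_{R_J}\}}\tilde f$, and the first term
is $o(M)$ as $h\to0$. The cube $\Lambda_{R_0}$, the $J$ annuli and the exterior of
$\Lambda_{R_J}$ evolve independently. So by (\ref{annuli}) and (\ref{far}), the
left-hand side of (\ref{correlation}) is at most
\[
\alpha(R_0)\cdot C^J\frac{\alpha(R_J)^2}{\alpha(R_0)^2}\cdot\frac C{\alpha(R_J)^2}
=\frac{C^{J+1}}{\alpha(R_0)} .
\]
If $L$ is large enough in terms of $\eta$, then by (\ref{onearm}) and Lemma 2.7,
\begin{equation} \label{final}
\frac{C^{J+1}}{\alpha(R_0)}\leq\frac{C_\eta t^{-C\eta}}{\alpha(r)}
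\leq C_\eta t^{-C\eta}N(r)r^{-\sigma}\leq C_\eta t^{-1+\sigma/d-C\eta}.
\end{equation}
For small $\eta$ this proves (\ref{correlation}) with $\gamma=\sigma/(2d)$.

Let $g_n$ be a subsequential limit, as $h\to0$, of the conditional expectation of
$f_h/M$ given the edges of $\Lambda_n$. Then $g_n\geq0$ and $\E g_n=1$. Since
$h/M\to0$, the function $g_n$ vanishes unless $o\lra\partial\Lambda_n$. Conditional
expectation only removes Fourier coefficients, so (\ref{correlation}) gives,
uniformly in $n$,
\begin{equation} \label{gn}
\E[g_n(\omega_0)g_n(\omega_t)]\leq Ct^{\gamma-1}\qquad(0<t\leq1).
\end{equation}

For $\tau\leq1$, the variable $\int_0^\tau g_n(\omega_t)\,dt$ has mean $\tau$ and
second moment at most $C\tau^{1+\gamma}$. It is therefore positive with probability
at least $c\tau^{1-\gamma}$. The edges that are open at some time in $[0,\tau]$ form
a percolation with parameter at most $p_c+\tau$. Letting $n\to\infty$, we obtain
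(ii).

For (i), fix $0<\gamma'<\gamma$ and consider the random measures
$\nu_n=g_n(\omega_t)\,dt$ on $[0,1]$. By (\ref{gn}), their total masses have mean $1$
and bounded second moments, and the energies
$\iint|t-t'|^{-\gamma'}d\nu_n(t)\,d\nu_n(t')$ have bounded means. So with positive
probability, infinitely many $\nu_n$ have mass at least $1/2$ and energy at most
$C$. A weak limit of these is a nonzero measure of finite energy. By Frostman's
lemma its support has dimension at least $\gamma'$.

For each $n$, this support lies in the closure of the set of times at which
$o\lra\partial\Lambda_n$. Hence $o$ percolates at every time of the support, except
possibly at the countably many times at which some edge is resampled. The process is
ergodic under time shifts, so the percolating times have dimension at least
$\gamma'$ almost surely. Letting $\gamma'\to\gamma$ proves (i). $\Cox$

\medskip\noindent
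{\bf Remark 2.9:}
The first inequality in (\ref{final}) gives more than positivity of the dimension.
If $\alpha(r)=r^{-a+o(1)}$ and $N(r)=r^{b+o(1)}$, then the proof shows that the
exceptional times have dimension at least $1-a/b$, and that
$\theta(p)\geq(p-p_c)^{a/b+o(1)}$. Scaling theory predicts $a/b=\beta$. The planar
values $a=5/48$ and $b=3/4$ give $31/36$, which is the exact dimension on the
triangular lattice \cite{GPS}. We have not proved matching upper bounds under (H1)
and (H2).

\end{document}
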